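\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{\textbf{A weakly turbulent Schwartz solution to the unperturbed cubic Nonlinear Harmonic Oscillator on $\R^2$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the defocusing cubic Schr\"odinger equation with harmonic potential on $\R^2$, with no external forcing, has arbitrarily small Schwartz solutions whose Sobolev norms of all sufficiently high orders tend to infinity as $t\to+\infty$. The growth comes from four ring-shaped solitons interacting through their Gaussian tails. Two of them hold a very large and very light ring, along which the fourth slides away from the origin. We add this configuration to any solution that converges to a nondegenerate periodic one, in such a way that the new solution has the same property, and we iterate.
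\end{abstract}

\section{Introduction}

\subsection{\textit{Setting of the problem and main result}}

Let $H=-\Delta+|x|^2$ on $\R^2$, and let $H^s_x$ be the domain of $H^{s/2}$. Its norm is equivalent to $\|u\|_{H^s}+\||x|^su\|_{L^2}$. The equation
\begin{equation}\label{nls}
i\partial_tu=Hu+|u|^2u
\end{equation}
is globally well posed in $H^s_x$ for $s\ge1$ and preserves the Schwartz class. Its energy bounds the $H^1_x$ norm. Chabert \cite{Cha} records as open the problem of finding a solution with $\|u(t)\|_{H^s_x}\to\infty$ for some $s>0$, and constructs one after adding to \eqref{nls} a smooth real potential which decays in time. We solve the problem for \eqref{nls} itself, with Schwartz data.

\begin{theorem}\label{main}
There is an absolute constant $s_0$ with the following property. For every $k\in\N$ and $\delta>0$ there is a Schwartz solution $u$ of \eqref{nls} such that $\|u(0)\|_{H^k_x}\le\delta$ and
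\[
\forall s>s_0\qquad \lim_{t\to+\infty}\|u(t)\|_{H^s}=\lim_{t\to+\infty}\||x|^su(t)\|_{L^2}=+\infty .
\]
In particular $\|u(t)\|_{H^s_x}\to+\infty$ for every $s>s_0$.
\end{theorem}

The solutions are not radial. We do not compute $s_0$, and we claim no rate of growth.

\subsection{\textit{Earlier works}}

The problem is the analogue for a harmonic trap of Bourgain's question \cite{Bou} on $\mathbb T^2$. There, growth by an arbitrary finite factor was obtained in \cite{CKSTT} and quantified in \cite{GK}. Unbounded orbits on $\R\times\mathbb T^d$ were found in \cite{HPTV}. Recently Chen constructed solutions on $\mathbb T^2$ whose $H^s$ norm tends to infinity \cite{Ch1}, and announced smooth ones \cite{Ch2}. Our outer iteration has the same form as Chen's: each solution converges exponentially to a simpler one, and its decaying part is kept at the next step. On the torus the limits lie in the invariant subspace of functions of one variable, where the equation is integrable. No such subspace is known for \eqref{nls}, and both our growth mechanism and our limiting solutions are different.

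For \eqref{nls}, polynomial upper bounds are proved in \cite{PTV,SZZ}. The published lower bounds that we know concern modified equations. Faou and Rapha\"el \cite{FR} treat the linear oscillator with a decaying potential, and \cite{Cha} extends their method to the cubic one. Schwinte and Thomann \cite{ST,Tho} use magnetic translations to obtain unbounded travelling waves and multi-solitons for two lowest Landau level equations coupled with opposite signs. Our rings bifurcate from stationary waves of the scalar lowest Landau level equation, whose linearization and instability were studied by G\'erard, Germain and Thomann \cite{GGT}.

We also borrow three classical ideas: adiabatic decoupling to all orders \cite{Nen}, spectral averaging \cite{CH}, and the use of arbitrarily accurate approximate solutions against an inverse that is polynomially bounded for well chosen parameters \cite{MM}.

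\subsection{\textit{Strategy of proof}}

In a rotating frame, \eqref{nls} is an equation with constant magnetic field, invariant under magnetic translations. It has solitons concentrated on circles of large radius, with any centre and arbitrarily small mass (Section 3). Disjoint rings repel each other weakly, and their centres follow a Hamiltonian system.

Take $N\to\infty$ and $D\simeq N^{1/k}$. Ring 1 has radius $D$ and surrounds the origin. Ring 2 has radius $D$ and lies next to it. Ring 3 has radius $N$ and is pinched between them, and the three rotate rigidly. Ring 4 has radius $D$. It starts at distance $10D$ from the origin, slides along ring 3, and converges to a saddle point at distance about $2N$ (Section 4). Rings 1 and 2 supply the energy, and ring 3 only transmits the force. Ring 3 can therefore be as light as we wish, while ring 4 has mass at least $N^{-2a}$ with $a$ \emph{independent of $k$}. The configuration starts small in $H^k_x$ and ends large in $H^s_x$ for $s>a$.

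The solution built at the previous step sits in the hole of ring 1. Its interaction with the rings is $O(N^{-\infty})$, but it lasts forever. To iterate we need an exact periodic limit, hence polynomial bounds for the linearized equation. Slow modes are localized, and we treat them explicitly (Section 5). Fast modes cross several objects, and we have no description of them. However, their eigenvalues move monotonically with the period, and they satisfy a definite energy estimate. The first fact gives the periodic limit, and the second lets us integrate backward from it (Section 6).

\section{Preliminaries}

\subsection{\textit{Notations and Landau levels}}

We write $\|\cdot\|$ for the $L^2$ norm, in space or in space-time. Put $x^\perp=(-x_2,x_1)$, $L=-ix^\perp\cdot\nabla$ and
\[
B=H-2L-2=(-i\nabla-x^\perp)^2-2 .
\]
The operators $H$ and $B$ commute, $0\le B\le 2H$, and $\spec B=4\N$. Let $\Pi$ be the projector onto $\ker B$, which has the orthonormal basis $e_p=(\pi p!)^{-1/2}(x_1+ix_2)^pe^{-|x|^2/2}$. Replacing $u(t)$ by $e^{2it(L+1)}u(t)$ preserves all the norms in Theorem \ref{main} and turns \eqref{nls} into
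\begin{equation}\label{mag}
i\partial_tu=Bu+|u|^2u .
\end{equation}
We work with \eqref{mag} from now on. It is invariant under phase changes, rotations, the magnetic translations $\tau_zu(x)=e^{iz^\perp\cdot x}u(x-z)$, and the reversal $u(t,x_1,x_2)\mapsto\bar u(-t,x_1,-x_2)$.

We write linearized equations on pairs $W=(W^+,W^-)$, which complexify $(w,\bar w)$. An operator $A$ acts on pairs as $\diag(A,\bar A)$ and keeps its name. With $D_t=i\partial_t$ on both components and $\sigma=\diag(1,-1)$, set
\[
\A_u=\sigma D_t-B-V(u),\qquad V(u)=\begin{pmatrix}2|u|^2&u^2\\ \bar u^2&2|u|^2\end{pmatrix},\qquad
\A^\kappa_u=e^{\kappa t}\A_ue^{-\kappa t}=\A_u-i\kappa\sigma .
\]
The \emph{frequencies} of a function are its spectrum with respect to $D_t$.

\subsection{\textit{Periodic solutions and the inductive step}}

Let $T\ge1$. A function is \emph{$(T,\gamma)$-periodic} if it is fixed by the reversal and $u(t+T,x)=e^{-i\gamma}u(t,-x)$. For such a bounded $u$, the operator $\A_u$ is self-adjoint on the corresponding $L^2$ space of pairs.

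A $(T,\gamma)$-periodic Schwartz solution $U$ is \emph{admissible} if $T/\pi$ is rational, $\gamma/\pi$ is irrational, and $\A_U$ is injective on that space. For instance $U=0$ is admissible. A Schwartz solution $u$ is \emph{asymptotically periodic} if, for some admissible $U$ and $\kappa_0>0$, we have $u-U=O(e^{-\kappa_0t})$ in every $H^s_x$ as $t\to+\infty$. Put
\[
\rho_N(u)=\min\big(\|u\|_{L^2(|x|\ge N)},\ \|\hat u\|_{L^2(|\xi|\ge N)}\big).
\]

\begin{proposition}\label{step}
There is an absolute constant $a$ with the following property. If $u$ is asymptotically periodic, $k\ge10$ and $\delta>0$, there are $N\ge1/\delta$ and an asymptotically periodic $u'$ such that:
\begin{enumerate}
\item[(i)] $\|u'(0)-u(0)\|_{H^k_x}\le\delta$;
\item[(ii)] for every $t\ge0$ there are $t'\ge t$ and $\theta\in\R$ with $\|u'(t)-e^{i\theta}u(t')\|\le\delta$;
\item[(iii)] $\rho_N(u'(t))\ge N^{-a}$ for all large $t$.
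\end{enumerate}
\end{proposition}

\subsection{\textit{Smoothing and localization}}

The smoothing effect \cite{BR,BPT} states that $\|\jx^{-1}H^{1/4}e^{-itH}f\|_{L^2([0,1]\times\R^2)}\le C\|f\|$. By Duhamel's formula on unit intervals,
\begin{equation}\label{kato}
\|\jx^{-1}H^{1/4}W\|\le C(\|W\|+\|\A_0W\|).
\end{equation}

\begin{lemma}\label{reg}
Suppose that $\A_0$ has an inverse of norm at most $\Gamma$, either on periodic pairs, or on $e^{-\kappa t}L^2([t_0,\infty))$ by integration from $+\infty$. In the second case all norms carry the weight $e^{\kappa t}$. If $u$ is bounded in every $H^j_x$, then
\[
\|W\|_{L^2H^s_x\cap L^\infty H^s_x}\le C'(\|W\|+\|\A_uW\|_{L^2H^s_x}),
\]
where $C'$ is polynomial in $\Gamma$ and in finitely many norms $\|u\|_{L^\infty H^j_x}$. Moreover, a periodic $H^3_x$ solution of \eqref{mag} is then Schwartz, and exponential convergence of a solution to it in $H^3_x$ implies the same convergence in every $H^s_x$.
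\end{lemma}

\begin{proof}
By the dual of \eqref{kato}, $\A_0^{-1}$ maps $\jx^{-1}L^2H^s_x$ to $L^2H_x^{s+1/2}\cap L^\infty H^{s+1/2}_x$ with norm $O(1+\Gamma)$. Iterate the identity $W=\A_0^{-1}(\A_uW+V(u)W)$. The nonlinear statements follow in the same way from $\|\jx fg\|_{H^s_x}\le C_s\|f\|_{H^s_x}\|g\|_{H^s_x}$, valid for $s\ge3$.
\end{proof}

\begin{lemma}\label{kernel}
Let $R\in4\N$, $|\omega|\le R+3$ and $j\ge1$. The kernels of $1_{B=R}$ and $1_{B>R}(B-\omega)^{-j}$ are bounded by $C_je^{CR}(1+|\log|x-y||)e^{-|x-y|^2/3}$.
\end{lemma}

\begin{proof}
Mehler's formula gives
\[
|e^{-tB}(x,y)|=\frac{|e^{2t}|}{2\pi|\sinh 2t|}\,e^{-\frac12\re(\coth2t)|x-y|^2}.
\]
The operator $e^{-R}1_{B=R}$ is a Fourier coefficient of $s\mapsto e^{-(1+is)B}$, which gives the first bound with the factor $Ce^R$. For the second, write $(B-\omega)^{-1}=\int_0^2e^{-t(B-\omega)}dt+e^{-2(B-\omega)}(B-\omega)^{-1}$, sum over the levels, and differentiate in $\omega$.
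\end{proof}

\subsection{\textit{Spectral theory}}

Let $U$ be admissible. By \eqref{kato}, $V(U)\A_0^{-1}$ is compact on periodic pairs, so $\A_U$ is invertible there. Let $M_0:W(0,x)\mapsto e^{i\gamma\sigma}W(T,-x)$ be the monodromy of $\A_UW=0$. It preserves the form $\langle\sigma W,W\rangle$. It is a compact perturbation of the free monodromy, whose two diagonal blocks have finite and disjoint spectra. In particular $\spec M_0$ is countable.

\begin{lemma}\label{pont}
There are $c_U,C_U>0$ with the following property. If $M$ preserves $\langle\sigma W,W\rangle$, is annihilated by a nonzero polynomial, and $\|M-M_0\|\le c_U$, then
\[
\|(M-\zeta)^{-1}\|\le C_U\dist(\zeta,\spec M)^{-C_U}\qquad(1/2\le|\zeta|\le2).
\]
\end{lemma}

\begin{proof}
Choose a Laurent polynomial $f$ which is real on the unit circle, positive on the spectrum of the first free block, negative on that of the second, and nonzero on $\spec M_0$. Then $\sigma f(M_0)$ is self-adjoint, invertible, and positive definite up to a compact operator. Hence, for $M$ near $M_0$, the $M$-invariant form $[W,W']=\langle\sigma f(M)W,W'\rangle$ is uniformly nondegenerate, with a fixed finite number $\nu$ of negative squares.

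By Pontryagin's theorem \cite[Ch.~IX]{Bog}, a unitary operator of such a space has an invariant nonpositive subspace of dimension $\nu$. Its orthogonal companion is invariant, nonnegative and of codimension $\nu$. It thus contains the range of $p(M)$, for a monic polynomial $p$ of degree $\nu$ with roots in $\spec M$. On this subspace $M$ is an isometry of a semidefinite product, so
\[
|[(M-\zeta)^{-1}p(M)W,p(M)W']|\le C\dist(\zeta,\spec M)^{-1}\|W\|\|W'\| .
\]
This bounds $q(M)(M-\zeta)^{-1}$, where $q(\lambda)=\bar p(1/\lambda)p(\lambda)$ also has its roots in $\spec M$. Since $(q(M)-q(\zeta))(M-\zeta)^{-1}$ is bounded, it remains to divide by $q(\zeta)$.
\end{proof}

\begin{lemma}[Spectral averaging]\label{aver}
On a space of periodic pairs, let $\A-\A_0$ be bounded and symmetric, and let $\A'$ or $\A'-B$ be bounded and symmetric. Let $0<\rho<1$ and $g=\rho^{3/2}$. Assume that $\langle\A'W,W\rangle>1/2$ whenever $\|W\|=1$ and $\|(\A-z\A')W\|\le2\rho$ for some nonreal $|z|\le\rho$. Then, for every orthogonal projector $P$ of finite rank, the inequality
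\[
\|g(\A-\vartheta\A'-ig)^{-1}P\|^2\le C\sqrt\rho\,\operatorname{rank}P
\]
holds for a set of $\vartheta\in[-\rho,\rho]$ of positive measure.
\end{lemma}

\begin{proof}
Taking imaginary parts, for the operator and for its adjoint, shows that $R(z)=(\A-z\A'-ig)^{-1}$ exists on the upper half-disc of radius $\rho$, with $\|R(z)\|\le2/(\im z+g)$. It is holomorphic inside and strongly continuous up to the diameter. Let $\phi$ be a unit vector. Moving the contour to the semicircle, where $|\rho^2-z^2|=2\rho\im z$, we get
\[
\int_{-\rho}^\rho(\rho^2-\vartheta^2)\,g\|R(\vartheta)\phi\|^2d\vartheta=\im\int_{-\rho}^\rho(\rho^2-\vartheta^2)\langle R(\vartheta)\phi,\phi\rangle d\vartheta\le4\pi\rho^2 .
\]
Sum over an orthonormal basis of the range of $P$.
\end{proof}

\section{Solitons}

\subsection{\textit{Existence and tails}}

\begin{lemma}\label{ring}
For large $m$ and $0<\mu\le m^{-C}$, the equation $BQ+|Q|^2Q=\mu Q$ has a solution $Q_{m,\mu}=f(|x|)e^{im\theta}$ with $f>0$ on $(0,\infty)$. The function $Q/\sqrt\mu$ is analytic in $|\mu|\le m^{-C}$ and equals $\|e_m\|_{L^4}^{-2}e_m+O(\mu m^C)$ in $L^2\cap L^\infty$. The mass is $I\simeq\mu\sqrt m$. With $s=|x|-\sqrt m$,
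\begin{equation}\label{tail}
f=\sqrt\mu\,e^{-s^2+O(\langle s\rangle)},\qquad f'/f=-2s+O(1),\qquad f''/f=4s^2+O(\langle s\rangle)\qquad(|s|\le m^{1/10}),
\end{equation}
and $f\le C\sqrt\mu\,e^{-s^2/3}$ everywhere. The two upper bounds on $f$ also hold for its derivatives in $|x|$ and $\log\mu$. Finally $\|\tau_zQ\|_{H^j_x}\le C_j\sqrt I(\sqrt m+|z|)^j$.
\end{lemma}

\begin{proof}
In the sector $L=m$, the spectrum of $B$ is simple, and its graph norm controls $L^\infty$. The function $\Phi=Q/\sqrt\mu$ solves $B\Phi=\mu(\Phi-|\Phi|^2\Phi)$. A Lyapunov--Schmidt reduction for its real profile gives the expansion. As $\|e_m\|_{L^4}^4\simeq m^{-1/2}$, this proves the estimates for bounded $s$.

The function $y=|x|^{1/2}f$ solves $y''=Py$, where
\[
P=(m/|x|-|x|)^2-(2|x|)^{-2}-2-\mu+f^2 .
\]
We have $P=4s^2+O(1)$ for $|s|\le2m^{1/10}$, and $\re P\ge s^2-C$ everywhere. Comparison for $|y|$ gives the upper bounds, also for complex $\mu$, hence for the $\mu$-derivatives. For real $\mu$, the Riccati equation for $y'/y$ gives \eqref{tail}. The last bound follows from $HQ=(2m+2+\mu-|Q|^2)Q$.
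\end{proof}

\subsection{\textit{Reduction to the lowest Landau level}}

Let $v$ be a function such that $V=V(v)$ satisfies $\|\partial_t^jV\|_{L^\infty}\le C_j\mu^{j+1}$ for all $j$. Fix an integer $r$ and let $\mu$ be small. Starting from $G=0$, iterate $r$ times
\begin{equation}\label{G}
G\leftarrow\sigma B^{-1}(1-\Pi)\big(i\dot G+G\Lambda-\sigma V(1+G)\Pi\big),\qquad \Lambda=\Pi\sigma V(1+G)\Pi .
\end{equation}
The resulting $G(t)$ and $\Lambda(t)$ are $O(\mu)$. They are finite sums of products of time derivatives of $V$, separated by factors $\Pi$ or $B^{-j}(1-\Pi)$.

\begin{lemma}\label{red}
Up to relative errors $O(\mu^r)$, the following hold for $0\le\kappa\le\mu$.
\begin{enumerate}
\item[(i)] $\A_v(1+G)\psi=\sigma(1+G)(D_t-\Lambda)\psi$ whenever $\psi=\Pi\psi$.
\item[(ii)] Every $F$ with frequencies in $[-2,2]$ can be written $F=\A^\kappa_vW+\sigma(1+G)g$, with $g=\Pi g$ and $\|W\|+\|BW\|+\|g\|\le C\|F\|$.
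\item[(iii)] If $\A_vW=0$ and $\partial_t^jW=O(\mu^j)$ for all $j$, then $W=(1+G)\Pi W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each iteration gains a factor $\mu$, and (i) is the fixed point equation for \eqref{G}. For (ii) take $W=(\A_0^\kappa)^{-1}(1-\Pi)F$ and $g=\sigma\Pi F$. The remainder $VW-\sigma Gg$ is $O(\mu)\|F\|$. Up to $O(\mu^\infty)$ its frequencies exceed those of $F$ by at most $1/(2r)$, so we can repeat $r$ times. In (iii), $Z=W-(1+G)\Pi W$ satisfies $\Pi Z=0$ and $\sigma BZ=D_tZ+O(\mu)Z$. Invert $B$ and iterate.
\end{proof}

\subsection{\textit{Spectrum of one ring}}

Take $v=e^{-i\mu t}Q_{m,\mu}$. After conjugation by $e^{i\mu t\sigma}$, the operator $D_t-\Lambda$ becomes $D_t-\mathcal D$, where $\mathcal D=\Lambda(0)-\mu\sigma$ is constant. By rotation invariance, $\mathcal D$ is a direct sum of blocks acting on $(e_{m+j},\bar e_{m-j})$, $j\in\Z$. The blocks with $|j|>m$ have dimension one.

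The \emph{null space} is spanned by the projections under $\Pi$ of $iQ$, $\partial_\mu Q$ and the two functions $\partial_z\tau_zQ|_{z=0}$. By Lemma \ref{red}, it is invariant and $\mathcal D$ is nilpotent on it, up to $O(\mu^{r-1})$. Put $j_*=2\sqrt{m\log(1+\sqrt2)}$, and call $m$ \emph{good} if it is even and $\dist(j_*,\Z)\ge1/4$.

\begin{lemma}\label{spec}
Let $m$ be large and good, and $\mu\le m^{-C}$. The null space has a complement spanned by eigenvectors of $\mathcal D$, and the corresponding projections in each block are $O(m^C)$. For each of these eigenvalues $\lambda(\mu)$, both $\lambda/\mu$ and $\lambda'$ equal $\omega+O(\mu m^C)$, where $\omega$ is independent of $\mu$ and of one of three kinds:
\begin{itemize}
\item hyperbolic: $|\im\omega|\ge c/m$;
\item exceptional: $\omega=\pm1/(m+1)$;
\item ordinary: $\omega$ is real and $cm^{-1/4}\le|\omega|\le2$.
\end{itemize}
In the last two cases a unit eigenvector satisfies $|\langle\sigma W,W\rangle|\ge m^{-C}$. The sign is that of $\omega$ in the exceptional case and that of $-\omega$ in the ordinary case.
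\end{lemma}

\begin{proof}
Up to $O(\mu m^C)$, block $j$ of $\mathcal D/\mu$ is (compare \cite{GGT})
\[
\begin{pmatrix}2v_j-1&b_j\\-b_j&1-2v_{-j}\end{pmatrix},\qquad
v_j=2^{-j}\binom{2m+j}{m}\Big/\binom{2m}{m},\qquad b_j=\frac{m!}{\sqrt{(m+j)!(m-j)!}} .
\]
Its eigenvalues are $v_j-v_{-j}\pm(f_j^2-b_j^2)^{1/2}$, where $f_j=v_j+v_{-j}-1$. Block $0$ is nilpotent. Blocks $\pm1$ have eigenvalues $0$ and $\mp1/(m+1)$. Taylor expansion gives, for $|j|\le C\sqrt m$ and $y=e^{-j^2/4m}$,
\[
f_j-b_j=\frac{j^2(3-j^2)}{16m^2}+O\Big(\frac{j^6}{m^3}\Big),\qquad f_j=2y-1+O(m^{-1}),\qquad b_j=y^2+O(m^{-1}),
\]
and $v_j-v_{-j}=O(m^{-1/2})$. Hence $f_j-b_j\le-c\min(j^4/m^2,1)$ for $|j|\ge2$. The function $y^2+2y-1$ vanishes at $|j|=j_*$, so $|f_j+b_j|\ge cm^{-1/2}$ for good $m$. Thus the blocks $2\le|j|<j_*$ are hyperbolic. For $|j|>j_*$ we have $f_j<-b_j$ and the square root is at least $cm^{-1/4}$, so the eigenvalues are ordinary. For $|j|>C\sqrt m$ the numbers $v_{\pm j},b_j$ are small by monotonicity, and the same conclusion holds.

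For $j\ne0$ the eigenvalues of a block are at least $c/m$ apart. This gives the bounds on the projections and on $\langle\sigma W,W\rangle$, and makes everything stable under the perturbation $O(\mu m^C)$.
\end{proof}

\section{Modulation}

\subsection{\textit{Choice of parameters}}

Fix $u$ and $k$ as in Proposition \ref{step}. We choose in turn a large absolute constant $a$, a large $C_*$ and a large integer $r$, and then let $N\to\infty$. Take good integers and a length
\[
m_3=N^2,\qquad m_1=m_2=m_4=D^2\ \text{ with }D\simeq N^{1/k},\qquad d=\sqrt{C_*\log N}.
\]
With $a'=2k+4a$, the frequencies $\mu=(\mu_1,\dots,\mu_4)$ range over the box
\[
\mu_1\in[1,2]N^{-a},\quad \mu_2\in[1,2]\frac{N^{-a}}{200},\quad \mu_3\in[N^{-2a'},N^{-a'}],\quad \mu_4\in[1,2]N^{-2a}.
\]
We write $Q_j=Q_{m_j,\mu_j}$ and $I_j=\|Q_j\|^2$.

\medskip\noindent\textbf{Conventions.} In exponents of $N$, the constant $C$ is absolute and independent of $a$. The constant $C_0$ may depend on $a$ and $k$, and $C_1$ may also depend on $C_*$ and $u$. \emph{None of these exponents depends on $r$}, although multiplicative constants may. The symbol $\eps$ stands for $e^{-cd^2}$ with a varying absolute $c>0$, so it absorbs factors $N^{C_0}$. A quantity is \emph{negligible} if it is $O(N^{-r'})$, where $r'\to\infty$ as $r\to\infty$. Negligible quantities absorb factors $N^{C_1}$.

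\medskip
Let $\mathcal L_j$ be the sum of the blocks of ring $j$ whose index is at most $d\sqrt{m_j}/2$ in absolute value. Its elements live within distance about $d/4$ of the ring. On the other blocks $\mathcal D=-\mu_j\sigma+O(\eps)$. Consider the eigenvalues on the four spaces $\mathcal L_j$, together with $\pm\mu_1$, which we count as ordinary. Sort them into seven \emph{classes}: null, hyperbolic with either sign of $\im\lambda$, exceptional with either sign, and ordinary with either sign. We require, for all $n\in\Z^4$ with $\sum n_j=0$ and $|n|\le N$,
\begin{equation}\label{NR}
|n\cdot\mu+\lambda-\tilde\lambda|\ge N^{-C_0}
\end{equation}
whenever $\lambda,\tilde\lambda$ are in different classes, and also when $\lambda=\tilde\lambda=0$ and $n\neq0$.

By increasing $C_0$, the set where \eqref{NR} fails can be given measure less than any prescribed power of $1/N$. Indeed there are at most $N^C$ conditions, and those involving a hyperbolic eigenvalue are automatic. In the others, the expression has derivative at least $N^{-3}$ along a fixed direction. For different classes, Lemma \ref{spec} shows that $\pm(1,1,1,1)$ works, unless one eigenvalue is exceptional for ring $j$ and the other is ordinary for another ring. In that case the derivative in $\mu_j$ is close to $n_j\pm1/(m_j+1)$. For $\lambda=\tilde\lambda=0$, use a coordinate with $n_j\ne0$.

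\subsection{\textit{Modulated equation}}

Let $Y$ be the set of $y=(\mu,z_1,\dots,z_4)$ such that \eqref{NR} holds and the circles $|x-z_j|=\sqrt{m_j}$ lie in $\{3D/4\le|x|\le5N\}$ at mutual distances at least $0.99d$. For $\varphi\in\mathbb T^4$ put
\[
K_j=e^{-i\varphi_j}\tau_{z_j}Q_j,\qquad E_{ij}=\int|K_i|^2|K_j|^2dx .
\]
We measure functions by $\sup_x e^{\dist(x,\mathfrak A)}|w(x)|$, where $\mathfrak A=\{D/2\le|x|\le10N\}$. Bounds in this section also hold for derivatives in $\varphi$, $y$ and $\nabla+ix^\perp$, at the cost of a factor $N^{C_0}$ per derivative. Note that $\nabla+ix^\perp$ commutes with $B$.

\begin{proposition}\label{manifold}
There are a function $K(\varphi,y)=\sum K_j+O(e^{-0.6d^2})$ and a vector field $X=\mu\cdot\partial_\varphi+b(y)\cdot\partial_y$ such that $iXK-BK-|K|^2K$ is negligible. The function $K$ is a finite sum of harmonics $e^{-in\cdot\varphi}$ with $\sum n_j=1$. Both $K$ and $X$ respect rotations and the reversal. Along $X$,
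\begin{equation}\label{ode}
\dot\varphi_j=\mu_j,\qquad\dot\mu_j=O(e^{-1.1d^2}),\qquad I_j\dot z_j=\nabla^\perp_{z_j}\sum_{i\ne j}E_{ij}+O(e^{-1.1d^2}).
\end{equation}
\end{proposition}

\begin{proof}
Start from $K=\sum K_j$ and $b=0$. If $s+s'\ge g$ then $2s^2+s'^2\ge\frac23g^2$, so \eqref{tail} gives
\begin{equation}\label{cross}
|K_i|^2|K_j|=O(e^{-0.64d^2})\qquad(i\ne j).
\end{equation}
This bounds the initial error. Put $A_0=i\mu\cdot\partial_\varphi-B$ and $V_jw=2|K_j|^2w+K_j^2\bar w$. By \eqref{NR} and Lemma \ref{kernel}, $A_0^{-1}=O(N^{C_0})$ on the harmonics that occur. Given $f$, consider the one-ring problem
\[
(A_0-V_j)w_j+ib_j\cdot\partial_{(\mu_j,z_j)}K_j=f,\qquad b_j\in\R^3 .
\]
On the harmonics $\pm n$ of $e^{i\varphi_j}w_j$, this is the linearized equation of ring $j$ at frequency $n\cdot\mu$. By Lemmas \ref{red} and \ref{spec} and \eqref{NR}, it is solvable with loss $N^{C_0}$. The only possible obstruction is the null space at $n=0$. Three of its directions are supplied by $b_j$, and the fourth by $(A_0-V_j)\partial_{\mu_j}K_j=-K_j$. We take the solution of least $L^2$ norm, which is smooth in $y$ and respects the symmetries. The identity
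\[
w_j-A_0^{-1}f=A_0^{-1}(V_jw_j-ib_j\cdot\partial K_j),
\]
with Lemma \ref{kernel} and elliptic regularity, gives the weighted bounds. It also shows that $V_i(w_j-A_0^{-1}f)=O(\eps)f$ for $i\ne j$. Therefore $w=A_0^{-1}f+\sum_j(w_j-A_0^{-1}f)$ satisfies
\[
\Big(A_0-\sum V_j\Big)w+\sum ib_j\cdot\partial K_j=f+O(\eps)f .
\]
Take for $-f$ the current error, and add $w$ to $K$ and $(b_j)$ to $b$. Every other term created contains an additional factor $K_iK_j$ with $i\ne j$, $K-\sum K_j$, $w$ or $b$. The error is thus multiplied by $O(\eps)$, and it is negligible after finitely many steps. We obtain $K-\sum K_j=O(e^{-0.6d^2})$, and the same bound for $b$.

To prove \eqref{ode}, take the real scalar product of the equation with $Z=iK_j$ or $Z=\partial_{z_j}K_j$, and average over $\varphi$. The term $(A_0-V_j)(K-\sum K_i)$ drops out because $(A_0-V_j)Z=0$. The terms $b_i\cdot\partial K_i$ with $i\neq j$ average to zero. By \eqref{cross}, all other terms containing $K-\sum K_i$ are $O(e^{-1.15d^2})$. We are left with
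\[
\re\Big\langle ib_j\cdot\partial K_j-2\sum_{i\ne j}|K_i|^2K_j,\ Z\Big\rangle=O(e^{-1.15d^2}),
\]
which is \eqref{ode}.
\end{proof}

\begin{lemma}\label{inter}
Let $j\neq3$, and let $g\in[d/2,2d]$ be the distance between circles $j$ and $3$, which may be nested or not. Then $E=E_{j3}$ satisfies
\[
\log E=-g^2+O(C_0\log N),\qquad g\le-E'/E\le3g,\qquad g^2\le E''/E\le9g^2 .
\]
Each fixed derivative in $g$ and $\log\mu$ is bounded by $N^{o(1)}E$.
\end{lemma}

\begin{proof}
Let $s,s'$ be the distances from $x$ to the two circles, so $s+s'\ge g$. By \eqref{tail}, the integrand is $\mu_j\mu_3e^{-2s^2-2s'^2+O(d)}$ for $s,s'\le10d$. It is at least $\mu_j\mu_3e^{-g^2-Cd}$ on a unit disc. Outside the set where $s,s'\in[0.4g,0.6g]$, we have $2s^2+2s'^2\ge1.02g^2$, so the contribution is $O(\eps)E$. On that set, $x$ lies between the circles, and the normal to circle 3 makes an angle $o(1)$ with the line of centres. Differentiate the factor $|K_3|^2$ under the integral and use Lemma \ref{ring}.
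\end{proof}

\subsection{\textit{Hamiltonian structure and escaping trajectory}}

Let $\Omega\simeq e^{-d^2}$. We write the positions in the frame rotating with angular velocity $-\Omega$.

\begin{proposition}\label{traj}
There is a ball of radius $N^{-C_0}$ on which \eqref{NR} holds, such that for $\mu$ in this ball the field $X$ has a trajectory $\zeta^*(t)=(\mu t,\mu,z^*)$, with $z^*$ constant and on the first axis, and a trajectory $\zeta(t)$, $t\ge0$, with the following properties.
\begin{enumerate}
\item[(a)] $|z_4^*|\ge2N$, $|z_j(0)|\le20D$ for $j\ne3$, $|z_1^*|+|z_2^*|\le3D$, and $\zeta-\zeta^*=O(N^{C_1}e^{-\Omega t/2})$.
\item[(b)] The first derivatives of $z^*$ in $\log\mu$ and $\log\Omega$ are $O(N^C)$.
\item[(c)] For $\Omega/20\le\kappa\le\Omega/10$, the linearized equation along $\zeta$ has a right inverse of norm $N^{C_1}$ on $e^{-\kappa t}L^2(\R_+)$.
\item[(d)] The linearized equation along $\zeta^*$ has a right inverse of norm $N^{C_1}$ on reversible $\pi/\Omega$-periodic sources.
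\end{enumerate}
The ball can be kept fixed when $\Omega$ changes by a relative amount $N^{-C_0}$.
\end{proposition}

\begin{proof}
Circle 2 will be inside circle 3, and circles 1 and 4 outside. Use the time $\Omega t$, and put $\iota_j=I_j/I_2$ and $\beta=\iota_4\simeq N^{-a}$. Up to $O(\eps)$ in $C^2$, system \eqref{ode} becomes $\dot\mu=0$ and
\begin{equation}\label{model}
\iota_j\dot z_j=\nabla_{z_j}^\perp(\mathcal F+\beta\mathcal H)\quad(j\le3),\qquad \dot z_4=\nabla^\perp_{z_4}\mathcal H,
\end{equation}
where
\[
\mathcal F=\Phi_1(|z_3-z_1|)+\Phi_2(|z_3-z_2|)+\frac12\sum_{j\le3}\iota_j|z_j|^2,\qquad \mathcal H=\Phi_4(|z_4-z_3|)+\frac12|z_4|^2 .
\]
Here $\Phi_j=E_{j3}/(\Omega I_2)$ for $j=1,2$, and $\Phi_4=E_{43}/(\Omega I_4)$. These functions are convex, $\Phi_2$ is increasing, and the other two are decreasing. All configurations below satisfy $N^{-C}\le\Phi_j\le N^C$. By Lemma \ref{inter}, the three gaps $g_j$ are then within $1\%$ of $d$, and the derivatives of $\Phi_j$ of order at most three are $O(N^C)$. The omitted $E_{ij}$ are $O(e^{-3d^2})$.

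\medskip\noindent\emph{Step 1: the first three rings.} Take first $\iota_3=\beta=0$. An equilibrium on the axis is given by
\[
-\Phi_1'=\Phi_2'=-\iota_1z_1=z_2=\phi,\qquad z_2-z_1=2D+g_1+g_2 .
\]
By monotonicity there is a unique solution, with $\phi\simeq D$. Since $\iota_1\ge49$, we have $|z_1|\le D/20$. The Hessian $S_0$ of $\mathcal F$ splits into an axial part, which is at least $N^{-C}$, and the transverse part
\[
-\frac{\phi}{z_3-z_1}(\xi_3-\xi_1)^2+\frac{\phi}{z_3-z_2}(\xi_3-\xi_2)^2+\iota_1\xi_1^2+\xi_2^2 .
\]
The coefficient of $\xi_3^2$ is at least $N^{-2}$, and the minimum over $\xi_3$ is $(\iota_1\xi_1+\xi_2)^2/(1+\iota_1)$. Therefore
\[
S_0\ge0,\qquad\langle S_0\xi,\xi\rangle+|\xi_1|^2+|\xi_2|^2\ge N^{-C}|\xi|^2 .
\]
The equilibrium persists for the true value of $\iota_3$, which we now restore.

Consider the system $\iota_j\dot\xi_j=(S(t)\xi+F)_j^\perp$, $j\le3$, with $S$ symmetric, and put
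\[
\mathcal E=\langle S\xi,\xi\rangle+\epsilon_0(|\xi_1|^2+|\xi_2|^2).
\]
Choose $\epsilon_0=N^{-C}$ small, and assume that $|S-S_0|+|\dot S|\le N^{-C'}$ for a larger absolute $C'$. Then $\mathcal E\ge N^{-C}\epsilon_0|\xi|^2$ and $|S\xi|\le N^C\sqrt{\mathcal E}$. When $F=0$, the first term of $\mathcal E$ has derivative $\langle\dot S\xi,\xi\rangle$, and the second has derivative $O(N^C\sqrt{\epsilon_0})\mathcal E$. Hence $|\dot{\mathcal E}|\le\mathcal E/100$. Integrating from $+\infty$, in the norms of $e^{-\kappa t}L^p$ with $1/20\le\kappa\le1/2$ and $p=2,\infty$, we get
\begin{equation}\label{rotor}
\|\xi\|\le N^C\iota_3^{-1}\|F\|\qquad\text{and}\qquad\|\xi\|\le N^C(\|F\|+\|\dot F_3\|).
\end{equation}
For the second bound, take $\xi_3+S_{33}^{-1}F_3$ as the new unknown.

\medskip\noindent\emph{Step 2: the fourth ring, for $\beta=0$.} Write $z_3=(c,0)$ and $z_4=z_3+\rho(\cos\alpha,\sin\alpha)$. Up to a constant,
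\[
\mathcal H=\Psi(\rho)-c\rho(1-\cos\alpha),\qquad \Psi(\rho)=\Phi_4(\rho)+\tfrac12(\rho+c)^2+\text{const}.
\]
The convex function $\Psi$ has its minimum, normalized to $0$, at a point $\rho_*$. Thus $(\rho_*,0)$ is a saddle, with $|z_4|\ge2N$. Follow the branch $\rho<\rho_*$, $0<\alpha<\pi$ of $\{\mathcal H=0\}$ until $|z_4|=10D$. On it $\Psi\simeq N^2\alpha^2$, and $N\le\Psi''\le N^3$ by Lemma \ref{inter}. Hence $-\Psi'\ge\sqrt{2N\Psi}$, and
\[
\dot\alpha=\partial_\rho\mathcal H/\rho\le-\alpha,\qquad \alpha\le|\nabla\mathcal H|\le N^C\alpha .
\]
This branch is a trajectory which starts at $|z_4|=10D$, moves outward, and converges to the saddle like $N^Ce^{-t}$. In the tangent and normal frame its linearization is triangular, with diagonal entries $\pm\frac{d}{dt}\log|\nabla\mathcal H|$. We integrate the normal component from $+\infty$ and the tangential one from $0$. This gives an inverse of norm $N^C$ in the spaces of Step 1.

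\medskip\noindent\emph{Step 3: coupling.} Linearize \eqref{model} along a trajectory that is $N^{-C}$-close to the previous one and has $|\dot z_j|\le N^{-C}$ for $j\le3$, with $C$ large. The only feedback of $\xi_4$ on the other rings is $F_3=\beta\,\partial_{z_3}\partial_{z_4}\mathcal H\,\xi_4$. By the second bound in \eqref{rotor}, it is a perturbation of relative size $\beta N^C\ll1$. So the full system, with the tangential component of $\xi_4(0)$ prescribed, is invertible with the bounds \eqref{rotor}.

Now increase the coupling coefficient from $0$ to $\beta$, and continue $z^*$ and $z(t)-z^*$ by the implicit function theorem. The axial Jacobian has inverse $O(N^C)$, so $\partial_\beta z^*=O(N^C)$. The source in the equation for $\partial_\beta(z-z^*)$ and its time derivative are $O(N^Ce^{-t/2})$. By \eqref{rotor}, so is $\partial_\beta(z-z^*)$. Since $\dot z$ solves the linearized system, \eqref{rotor} also gives $\dot z_j=O(\beta N^Ce^{-t/2})$ for $j\le3$. For large $a$ the closeness assumptions thus persist up to the true value of $\beta$.

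Finally restore the $O(\eps)$ terms, with $\mu$ as an unknown. On the axis, reversibility forces $\dot\mu$ and the axial velocities to vanish. So the equilibrium persists, and Lemma \ref{inter} gives (b). The linearized system in $(\mu,z)$ is triangular up to $O(\eps)$, with inverse $O(N^{C_0})$. The trajectory therefore persists by contraction. Integrating $\dot\varphi=\mu$ from $+\infty$ gives (a) and (c).

\medskip\noindent\emph{Step 4: periodic sources.} Expand in Fourier series, with frequencies in $2\Z$. Constant reversible sources are solved by varying $\mu$ and the axial positions. For the other modes, since the dimension is fixed, it suffices that the spectrum of \eqref{model} at $z^*$ stay at distance $1/4$ from $2i\Z\setminus\{0\}$.

For $\iota_3=\beta=0$ the characteristic polynomial has degree six. Its roots are $0,0$ (rotation), $\pm i$ (centre of mass) and two real numbers (the saddle). For the true values, six roots are within $o(1)$ of these. The other two are $\pm i\nu$, with $\nu=(1+o(1))\sqrt{\det S_{33}}/\iota_3$. The number $\nu$ is $N^{C_0}$-Lipschitz in $\mu$ and $\log\Omega$, and it varies by more than $2$ as $\mu_3$ crosses its interval. Hence $\dist(\nu,2\Z)\ge1/2$ on a set of measure at least $N^{-C_0}$. Centre the ball at a point of this set where \eqref{NR} holds, and increase $C_0$.
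\end{proof}

In the fixed frame, put $v(t)=K(\zeta(t))$ and $v^*(t)=K(\zeta^*(t))$. They solve \eqref{mag} up to negligible errors, are negligible for $|x|\le2D/5$, and satisfy the hypothesis of Lemma \ref{red} with $\mu=\mu_1$. We extend $v$ to $t<0$ by continuing $\zeta$ and cutting off on the time scale $1/\mu_1$.

\section{The linearized equation}

Let $U$ be the admissible limit of $u$, with parameters $(T_0,\gamma_0)$. Writing $U(t)=e^{-i\gamma t/T}U_1(t/T)$ turns \eqref{mag} into
\begin{equation}\label{norm}
i\partial_\theta U_1+\gamma U_1=T(BU_1+|U_1|^2U_1),
\end{equation}
on a space independent of $(T,\gamma)$. Since $\A_U$ is invertible, Lemma \ref{reg} lets us solve \eqref{norm} as a formal Taylor series at $(T_0,\gamma_0)$, with Schwartz coefficients. Truncate it at order $kr$. For $(T_1,\gamma_1)=(T_0,\gamma_0)+O(1/D)$ we obtain a $(T_1,\gamma_1)$-periodic function $\tilde U$ which solves \eqref{mag} up to a negligible error. It is bounded in the Schwartz class, as are its time derivatives.

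Let $l\in[e^{d^2},2e^{d^2}]$ be prime, and set
\[
T_1=T_0+1/D,\quad\gamma_1\in[\gamma_0,\gamma_0+1/D],\qquad T=lT_1,\quad\gamma=l\gamma_1,\quad\Omega=\pi/T .
\]
Let $\mu^0$ be the centre of the ball in Proposition \ref{traj}, and let $\gamma'\in[0,2\pi)$ be $\gamma$ modulo $2\pi$. Take
\[
\mu_j=(\gamma'+2\pi n_j)/T,\qquad n_j=\lfloor T\mu_j^0/2\pi\rfloor .
\]
As $l$ is odd and the $m_j$ are even, both $\tilde U$ and $v^*$ are $(T,\gamma)$-periodic. We consider two settings.
\begin{itemize}
\item[(P)] Pairs are $(T,\gamma)$-periodic, $\kappa=0$, and the rings are $v^*$.
\item[(W)] Sources are in $L^2(\R\times\R^2)$, $\Omega/20\le\kappa\le\Omega/10$, the rings are $v$, and equations are required only for $t\ge0$.
\end{itemize}
In statements covering both settings, $v$ stands for $v^*$ in (P). We say that $W$ is an \emph{approximate solution} of $\A W=F$ if $\|W\|+\|BW\|\le N^{C_1}\|F\|$ and $\|\A W-F\|/\|F\|$ is negligible.

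\subsection{\textit{Slow sources away from the origin}}

\begin{lemma}\label{outer}
Let $F$ have frequencies in $[-2,2]$ and vanish for $|x|\le D/10$. Then $\A_v^\kappa W=F$ has an approximate solution which is negligible for $|x|\le D/20$. In (P) this holds, for each $l$, for all $\gamma'$ outside a set of measure $1/10$ independent of $F$.
\end{lemma}

\begin{proof}
By Lemma \ref{red} it suffices to solve $(D_t-i\kappa-\Lambda)\psi=g$ in the range of $\Pi$. Replacing $\partial_t$ by $X$ in \eqref{G} makes $\Lambda$ and $G$ functions of $(\varphi,y)$.

\medskip\noindent\emph{Step 1: separating the rings.} We have $V(K)=\sum V(K_j)+O(\eps)$ and $b=O(\eps)$. By Lemma \ref{kernel}, every product in \eqref{G} containing two different rings is $O(\eps)$. Thus $\Lambda$ and $G$ are, up to $O(\eps)$, the sums of the four one-ring operators.

The map $J:\bigoplus\mathcal L_j\to\operatorname{Ran}\Pi$, $(w_j)\mapsto\sum\tau_{z_j}w_j$, satisfies $J^*J=1+O(\eps)$. Replace it by the isometry $J(J^*J)^{-1/2}$. Extend $\Lambda$ by zero to $(\bigoplus\mathcal L_j)\oplus\operatorname{Ran}\Pi$ and conjugate by the unitary involution
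\[
\begin{pmatrix}0&J^*\\J&1-JJ^*\end{pmatrix}.
\]
Then conjugate by $e^{i\varphi_j\sigma}$ on $\mathcal L_j$ and by $e^{i\varphi_1\sigma}$ on the last summand. The generator becomes
\[
\mathcal D_{\rm tot}+R(\varphi,y),\qquad\mathcal D_{\rm tot}=\bigoplus_j\mathcal D_j|_{\mathcal L_j}\oplus(-\mu_1\sigma).
\]
Here $R=O(\eps)$ is a finite sum of harmonics $e^{-in\cdot\varphi}$ with $\sum n_j=0$.

\medskip\noindent\emph{Step 2: separating the classes.} By \eqref{NR} and Lemma \ref{spec}, the map $S\mapsto(n\cdot\mu)S-[\mathcal D_{\rm tot},S]$ has an inverse of norm $N^{C_0}$ on operators between different classes. A conjugation by $1+S$, with $S=O(\eps)$, therefore removes the part of $R$ between different classes. The new such terms, including $b\cdot\partial_yS$, are smaller by a factor $\eps$. After finitely many steps the seven classes are decoupled up to a negligible error. The generator is still $\mathcal D_{\rm tot}+O(\eps)$.

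The sixteen vectors $\Pi\partial_{(\varphi,y)}K$ span a space which is $\eps$-close to the null class. So we can split $g$ into a combination of these vectors and components in the six other classes.

\medskip\noindent\emph{Step 3: solving.} In the hyperbolic classes, $|\im\lambda|\ge N^{-C_0}$ dominates $\eps$ and $\kappa$, and we integrate in the decaying direction.

By Lemma \ref{red}(i), the form $\langle\sigma(1+G)\psi,(1+G)\psi\rangle$, extended by $\sigma$ to the added summand, is conserved up to a negligible rate. By Lemma \ref{spec}, on each exceptional or ordinary class it equals $\pm1+O(\eps)$ in a basis of normalized eigenvectors. Conjugating by its square root, the equation on this class has, up to a negligible error, a self-adjoint generator $\diag(\lambda)+O(\eps)$. In (W) we integrate from $+\infty$ and lose $1/\kappa$.

In (P), vary $\gamma'$. The functions $\varphi_i-\varphi_j$ do not change, $T\partial_{\gamma'}\mu_j=1$, and $T\partial_{\gamma'}z^*=O(N^{C_0})$. So $T\partial_{\gamma'}$ of the generator is $\diag(\lambda')+O(\eps)$. It has a fixed sign, and its size is between $N^{-3}$ and $3$. The eigenphases of the monodromy therefore move monotonically, with speeds in this range. The modes $e_p$ with $p\ge N^3$ are free up to a negligible error, and their multipliers are $\pm e^{\pm i\gamma}$. Only $N^C$ other eigenphases remain. Hence, outside a set of $\gamma'$ of measure $1/10$, all multipliers are at distance $N^{-C}$ from $1$, and the periodic problem is solvable. We average the solution with its reversal, so that the remaining source is reversible.

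For the remaining source, differentiating the equation of Proposition \ref{manifold} gives, up to negligible errors,
\[
\A_v(\partial K\,\xi)=i\sigma\,\partial K\,(\dot\xi-DX\,\xi),\qquad \partial K=(1+G)\Pi\,\partial K .
\]
The second identity is Lemma \ref{red}(iii). We conclude with Proposition \ref{traj}(c) or (d).

\medskip\noindent\emph{Step 4: localization.} By Lemma \ref{kernel}, the functions produced by Lemma \ref{red}(ii), and the ranges of $G$ and $\Lambda$, are negligible on $|x|\le D/20$. So $(D_t-i\kappa)\psi$ is negligible there. So is $\psi$, by integration from $+\infty$ in (W), and because $\dist(\gamma,\pi\Z)\ge N^{-C}$ in (P).
\end{proof}

\subsection{\textit{Sources near the origin}}

The shift $T_1-T_0=1/D$ creates a band of nonresonant Landau levels, which separates the old solution from the rings.

\begin{lemma}\label{inner}
Let $F$ have frequencies in $[-D^{1/4},D^{1/4}]$ and be supported in $|x|\le D/10$. Then $\A^\kappa_{\tilde U}W=F$ has an approximate solution which is negligible for $|x|\ge2D/5$. For each $\gamma_1$, this holds in (P) for all but $O(D^4)$ primes $l$, and in (W) for some $\kappa$. These choices are independent of $F$.
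\end{lemma}

\begin{proof}
Fix a small $c>0$ depending on $U$, and let $P=1_{B\le cD}1_{H\le D^2/10}$, which has rank $O(D^4)$. Agmon estimates for the joint eigenfunctions show that the operators
\begin{equation}\label{agmon}
1_{|x|\ge2D/5}P\qquad\text{and}\qquad1_{|x|\le D/10}(1_{B\le cD}-P)
\end{equation}
are negligible. For the second, note that $L\ge D^2/21$ on these eigenfunctions, so $(L/|x|-|x|)^2\ge D^2/20$ for $|x|\le D/8$.

Write $V=V(\tilde U)$. Its $j$-fold commutator with $B$ is a magnetic differential operator of order $j$ with bounded coefficients. Hence
\begin{equation}\label{off}
\|1_{\mathcal I}(B)V1_{\mathcal I'}(B)\|=O(D^{-\infty})\quad\text{if }\mathcal I\subset[0,D]\text{ is an interval and }\dist(\mathcal I,\mathcal I')\gtrsim D .
\end{equation}

\medskip\noindent\emph{Step 1: high levels of the source.} The function $W_1=(\A_0^\kappa)^{-1}1_{B>cD/4}F$ is $O(1/D)\|F\|$. By Lemma \ref{kernel} it is negligible for $|x|\ge D/4$. Up to a negligible error, the remainder $VW_1$ is supported in $|x|\le D/10$ and has frequencies $O(D^{1/4})$. Iterating and using \eqref{agmon}, we may assume that $F=1_{B\le cD/4}PF$.

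\medskip\noindent\emph{Step 2: a finite-dimensional model.} In the variables of \eqref{norm}, consider
\[
\sigma D_\theta+\gamma_1-T_0B-P(B/D+T_1V)P .
\]
On the range of $P$ this is $T_1P\A_{\tilde U}P$. Its monodromy $M$ is annihilated by a polynomial and has $O(D^4)$ points in its spectrum. We have $\|PB/D\|\le c$, and by \eqref{kato} the term $V-PVP$ changes the monodromy by $O(D^{-1/4})$. Thus $\|M-M_0\|\le c_U$ for small $c$, and Lemma \ref{pont} applies.

Decompose $F$ into Bloch components with multiplier $\zeta$ over one period $T_1$. In (W) we need the resolvent of $M$ on $|\zeta|=e^{-\kappa T_1}$. We choose $\kappa$ so that this circle is at distance $\Omega D^{-5}$ from $\spec M$. In (P) we need it at $\zeta^l=1$. The roots $\zeta\ne1$ belonging to all our primes are $e^{-2d^2}$-separated. So for all but $O(D^4)$ primes they are at distance $e^{-3d^2}$ from $\spec M$. The component $\zeta=1$ is reversible. On such pairs the model is invertible, because $\A_U$ is, $c$ is small, and $(V-PVP)\A_0^{-1}\to0$ in norm. In both settings we obtain $W=PW$ with $P\A^\kappa_{\tilde U}W=F$ and $\|W\|\le N^{C_1}\|F\|$.

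\medskip\noindent\emph{Step 3: removing the truncation.} On a Bloch component and on the level $B=4q$, the real parts of the eigenvalues of $T_1\A_0^\kappa$ are congruent modulo $\pi$ to
\[
\gamma_1\pm\arg\zeta-4qT_0-4q/D .
\]
Since $T_0/\pi$ is rational, $4qT_0$ takes finitely many values modulo $\pi$. For small $c$ there is therefore an interval $\mathcal I\subset[cD/2,cD]$ of length $cD/20$, depending on $\zeta$, on which $\A_0^\kappa$ has a bounded inverse. Let $\chi_j$ be the spectral projectors of $B$ on finitely many increasing subintervals of $\mathcal I$, with margins $\simeq D$, the first being the middle half. Put $a_j=\|\chi_jW\|+\|\A_0^\kappa\chi_jW\|$. As $\chi_jF=0$, estimates \eqref{off} and \eqref{kato} give
\[
a_j\lesssim\|V\chi_{j+1}W\|+O(D^{-\infty})\|W\|\lesssim D^{-1/4}a_{j+1}+O(D^{-\infty})\|W\| .
\]
So $W$ is negligible on the middle half of $\mathcal I$. Discard all levels above the midpoint of $\mathcal I$. By \eqref{agmon} and \eqref{off}, what remains is the required approximate solution.
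\end{proof}

\subsection{\textit{An a priori estimate}}

By Fubini's theorem we can fix $l$ and $\gamma_1$ for which both lemmas hold in (P). Put
\[
P_1=1_{|D_t|\le2},\qquad P_2=1_{|x|\le D/10}1_{|D_t|\le D^{1/4}} .
\]
The function $\tilde U$ is negligible for $|x|\ge D/20$, and $v$ is negligible for $|x|\le2D/5$. So the two lemmas give approximate solutions of $\A^\kappa_{\tilde U+v}W=P_jZ$ for $j=1,2$. Pairing with $Z$ yields
\begin{equation}\label{obs}
\|P_1Z\|+\|P_2Z\|\le N^{C_1}\|(1+B)^{-1}\A_{\tilde U+v}^{-\kappa}Z\|+(\text{negligible})\|Z\| .
\end{equation}
This holds for all periodic $Z$ in (P), and for all $Z$ supported in $t>0$ in (W). In (W) we only used $T_1-T_0=(1+o(1))/D$, so the estimate remains valid there after the small changes of $(T,\gamma)$ made below.

\section{Periodic limit and backward integration}

\subsection{\textit{The new periodic solution}}

\begin{proposition}\label{closing}
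After a change of $(T,\gamma)$ of size $O(e^{-d^2})$, with $l$ and the $n_j$ fixed, there is an admissible $(T,\gamma)$-periodic solution $U'$ such that $U'-\tilde U-v^*$ is negligible in $L^\infty H^k_x$.
\end{proposition}

\begin{proof}
It suffices to find parameters with $T/\pi$ rational and $\gamma/\pi$ irrational such that $\A_0$ and $\A=\A_{\tilde U+v^*}$ have inverses of norm $N^{C_1}$. Indeed, Lemma \ref{reg} and a contraction in $L^2H^k_x\cap L^\infty H^k_x$ then give $U'$, because the error of $\tilde U+v^*$ is negligible. This solution is Schwartz and $\A_{U'}$ is invertible.

Let $\Pi_n=1_{H\le n}1_{|D_t|\le n^2}$, which has rank $O(Tn^4)$. By \eqref{kato},
\begin{equation}\label{comp}
\|\jx^{-1}(1-\Pi_n)W\|\lesssim n^{-1/4}(\|W\|+\|\A W\|).
\end{equation}

\medskip\noindent\emph{Step 1: varying the period.} Replace $T$ by $(1+\vartheta)T$ with $\gamma$ fixed, and rescale time so that the function space does not change. The operator becomes
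\[
\A-\vartheta\A'+O(N^{C_1}\vartheta^2),\qquad\A'=B+V',
\]
with a bounded remainder. The part of $V'$ coming from $\tilde U$ is bounded in the Schwartz class. By Proposition \ref{traj}(b), the part coming from $v^*$ is $O(\mu_1N^C)$, which is $o(1)$ for large $a$.

We check the hypothesis of Lemma \ref{aver} for $\rho\le N^{-C_1}$. Suppose that $\|W\|=1$, $\|(\A-z\A')W\|\le2\rho$ and $\langle\A'W,W\rangle\le1/2$. By \eqref{obs}, $P_1W$ and $P_2W$ are $o(1)$. The norms of $B^{1/2}W$ and $(1+B)^{-1}D_tW$ are bounded, so $1_{|D_t|>D^{1/4}}W=o(1)$. Thus $W=o(1)$ on $|x|\le D/10$, and both $V(\tilde U+v^*)W$ and $V'W$ are $o(1)$. It follows that
\[
4\|(1-\Pi)W\|^2\le\langle BW,W\rangle\le1/2+o(1).
\]
The equation also gives $D_t\Pi W=o(1)$, so $\Pi W=\Pi P_1W+o(1)=o(1)$. This contradicts $\|W\|=1$.

Let $n=N^{C_1}$ be given. Apply Lemma \ref{aver} to $\Pi_n$, with $\rho$ a sufficiently small power of $1/N$. The remainder $N^{C_1}\rho^2$ is much smaller than $g/n$. Commuting $D_t$ with the resolvent $R=(\A-\vartheta\A'-ig)^{-1}$ and using the equation gives $\|BR\Pi_n\|\le N^{C_1}$. So $R\Pi_n$ is $N^{C_1}$-Lipschitz in $\vartheta$, and we may choose the new $T/\pi$ rational with denominator at most $N^{C_1}$. By duality and \eqref{comp}, the new operator $\A$ satisfies
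\begin{equation}\label{far}
\|\jx^{-1}W\|\lesssim n^{-1/4}(\|W\|+g^{-1}\|\A W\|).
\end{equation}

\medskip\noindent\emph{Step 2: varying the phase.} Replace $\gamma$ by $\gamma-T\vartheta$ and conjugate by the corresponding phase. The operator becomes
\[
\A-\vartheta(1-V'')+O(N^{C_1}\vartheta^2),\qquad|V''|\le N^{C_0}\jx^{-1}.
\]
We take $n$ in Step 1 so large that \eqref{far} gives $\|V''W\|\le\frac1{10}(\|W\|+g^{-1}\|\A W\|)$.

The spectrum of $\A_0$ now lies in an arithmetic progression of step at least $N^{-C_1}$. A first shift, small enough to preserve \eqref{far}, therefore gives $\|\A_0^{-1}\|\le N^{C_1}$. On a much smaller interval this bound persists, and the hypothesis of Lemma \ref{aver} holds with $\A'=1-V''$. We obtain \eqref{far} again, with $\gamma/\pi$ irrational, for any prescribed $n'=N^{C_1}$ and some $g'\ge N^{-C_1}$. Choose $n'$ so large that
\[
\|\A_0^{-1}V(\tilde U+v^*)W\|\le\tfrac12(\|W\|+\|\A W\|/g').
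\]
Since $W=\A_0^{-1}(\A W+V(\tilde U+v^*)W)$, we get $\|W\|\le N^{C_1}\|\A W\|$.
\end{proof}

\subsection{\textit{Linear estimate on the half-line}}

We now use the parameters of Proposition \ref{closing} and the $\kappa$ of Lemma \ref{inner}.

\begin{lemma}\label{half}
The operator $\A_{\tilde U+v}$ has a right inverse of norm $N^{C_1}$ from $e^{-\kappa t}L^2(\R_+;H^k_x)$ to $e^{-\kappa t}(L^2\cap L^\infty)(\R_+;H^k_x)$.
\end{lemma}

\begin{proof}
Put $\A^*=\A^{-\kappa}_{\tilde U+v}$. By duality and Lemma \ref{reg}, it suffices to prove $\|Z\|\le N^{C_1}\|\A^*Z\|$ for test functions supported in $t>0$. Let $e$ denote any quantity of the form $N^{C_1}\|\A^*Z\|+(\text{negligible})\|Z\|$. By \eqref{obs}, $\|P_1Z\|+\|P_2Z\|\le e$.

Let $Z_1=1_{D_t>1}Z$. Up to negligible errors, $V(v)$ has frequencies in $[-1,1]$, and $V(\tilde U)$ has frequencies at most $D^{1/4}/2$ and support in $|x|\le D/10$. The commutator of $1_{D_t>1}$ with the potential thus involves only $P_1Z$ and $P_2Z$, and $\|\A^*Z_1\|\le e$. The imaginary part of $\langle\A^*Z_1,Z_1\rangle$ gives
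\[
\kappa\,\big|\|Z_1^+\|^2-\|Z_1^-\|^2\big|\le e\|Z_1\| .
\]
The real part of the equation for the second component, in which $D_t$, $B$ and $2|\tilde U+v|^2$ have the same sign, gives
\[
\|D_t^{1/2}Z_1^-\|^2\le\|Z_1^+\|\,\|(\tilde U+v)^2Z_1^-\|+e\|Z_1\| .
\]
Since $v=o(1)$ uniformly and $\|P_2Z\|\le e$, we have $\|(\tilde U+v)^2Z_1^-\|\le o(1)\|D_t^{1/2}Z_1^-\|+e$. Hence $\|Z_1^-\|^2\le o(1)\|Z_1^+\|^2+e\|Z_1\|$. As $\kappa\ge N^{-C_1}$, we get $\|Z_1\|\le e$. The part $1_{D_t<-1}Z$ is treated symmetrically, so $\|Z\|\le e$.
\end{proof}

\subsection{\textit{Proof of Proposition \ref{step}}}

We first adapt the decaying part $q=u-U$ to $\tilde U$. Put $h=(T_1-T_0,\gamma_1-\gamma_0)=O(1/D)$, and solve
\begin{equation}\label{trans}
i\partial_t\tilde q=B\tilde q+|\tilde U+\tilde q|^2(\tilde U+\tilde q)-|\tilde U|^2\tilde U
\end{equation}
as a Taylor series in $h$ with constant term $q$. The $h$-derivatives of $\tilde U$ grow polynomially in $t$. Each coefficient therefore solves $\A_uW=F$ with an exponentially decaying Schwartz source.

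Such an equation has a Schwartz solution with any slightly smaller decay rate $\kappa'$ for which the circle $|\zeta|=e^{-\kappa'T_0}$ misses the countable set $\spec M_0$. Indeed $\A_U^{\kappa'}$ is then invertible by Bloch decomposition, $\A_u-\A_U$ is a small perturbation for large $t$, and Lemma \ref{reg} gives regularity. Truncating at order $kr$, we get $\tilde q=q+O(D^{-1}e^{-\kappa_0t/2})$, which solves \eqref{trans} up to a negligible error.

Now put
\[
u^{\rm app}=U'+\tilde q+(v-v^*).
\]
Up to a negligible term this is $(\tilde U+\tilde q)+v$, a sum of two approximate solutions whose products are negligible. So its error is negligible in $H^k_x$, uniformly for $t\ge0$. As $U'$ is exact, the error is also $O(N^{C_1}e^{-\Omega t/2})$. Taking the geometric mean, it is negligible in $e^{-\kappa t}L^2H^k_x$.

Choose $t_1=C_1\log N$ so that, for $t\ge t_1$, the function $\tilde q$ is much smaller than the reciprocal of the bound in Lemma \ref{half}. A contraction on $[t_1,\infty)$ gives an exact solution $u'$ with $e^{\kappa t}(u'-u^{\rm app})$ negligible in $L^\infty H^k_x$. By Lemma \ref{reg}, $u'$ is Schwartz and asymptotically periodic, with limit $U'$.

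On $[0,t_1]$ the centres move by $o(1)$, so Lemma \ref{ring} gives
\[
\|v(t)\|_{H^k_x}\lesssim\sqrt{I_1}\,D^k+\sqrt{I_3}\,N^k+\eps=o(1).
\]
Thus $u^{\rm app}$ is bounded in $H^k_x$ there, independently of $r$. Gronwall's lemma loses only $N^{C_1}$, so $u'-u^{\rm app}$ is negligible down to $t=0$. This proves (i) for large $N$.

For (ii), note that $\sup_t\|v(t)\|=o(1)$. Fix $t_0$ such that $\|q(t)\|\le\delta/4$ for $t\ge t_0$. On $[0,t_0]$ we have $u'-u=o(1)$. For $t\ge t_0$, the function $u'(t)$ is within $\delta/2$ of $e^{i\theta}U(t'')$ for some $\theta$ and $t''$. Take $t'=t''+2jT_0$ with $j$ large.

For (iii), at large times $u'=\tilde U+\sum K_j+O(\eps)$, with the centres at a rotation of $z^*$. The functions $\tilde U$, $K_1$, $K_2$ and their Fourier transforms are negligible outside the disc of radius $N$, and $\|K_3\|=o(N^{-a})$. Since $|z_4^*|\ge2N$, both $K_4$ and $\hat K_4$ have almost all their mass outside this disc. This mass is $I_4\simeq DN^{-2a}$, which proves (iii). \qed

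\section{Proof of Theorem \ref{main}}

We may assume $k\ge10$ and $\delta\le1$. Start from $u_0=0$. Given $u_0,\dots,u_n$ and $N_1,\dots,N_n$, apply Proposition \ref{step} to $u_n$ with the index $k+n$ and the tolerance
\[
\delta_n=2^{-n-2}\min(\delta,N_1^{-a},\dots,N_n^{-a}).
\]
This gives $u_{n+1}$, a number $N_{n+1}\ge2^n$, and a time $t_{n+1}$ after which $\rho_{N_{n+1}}(u_{n+1}(t))\ge N_{n+1}^{-a}$.

By (i), the data $u_n(0)$ converge in every $H^s_x$ to a Schwartz function of $H^k_x$ norm at most $\delta$. Let $u$ be its solution. Then $u_n(t)\to u(t)$ for each $t$.

The functional $\rho_{N_n}$ is $1$-Lipschitz on $L^2$ and invariant under phases. By (ii), the quantity $\inf_{t\ge t_n}\rho_{N_n}(u_j(t))$ decreases by at most $\delta_j$ from $j$ to $j+1$. Therefore
\[
\forall n\ge1\quad\forall t\ge t_n\qquad\rho_{N_n}(u(t))\ge\tfrac12N_n^{-a}.
\]
Both $\|u(t)\|_{H^s}$ and $\||x|^su(t)\|_{L^2}$ are thus at least $\frac12N_n^{s-a}$ for all $t\ge t_n$. Since $N_n\to\infty$, the theorem holds with $s_0=a$. \qed

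\end{document}
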